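\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\DeclareMathOperator{\Ddim}{Ddim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Br}{Bar}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}

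\title{Diagonal Dimension and Categorical Morse Inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The diagonal dimension of a smooth projective variety $X$ is the number of cones needed to build its diagonal from external products. It lies between $\dim X$ and $2\dim X$. Elagin and Lunts expected it to exceed $\dim X$ for most varieties, and Olander proved this for curves. We confirm the expectation for complex varieties of every dimension. If the diagonal dimension equals $\dim X$, then $X$ is of Fano type. At the other extreme, a very general hypersurface of large degree in any smooth projective variety has diagonal dimension $2\dim X$. We also show that the invariant is not additive under products, and that it jumps by arbitrarily large amounts in smooth families.
\end{abstract}

\section{Introduction}

A Morse function cuts a manifold into cells, and it cuts the diagonal into products of cells. Many descriptions of categories have the same shape. Beilinson's resolution on projective space, the two-term resolution of a path algebra, and the cellular resolutions on toric varieties all assemble an identity functor, one level at a time, from functors that factor through a point. In topology, the inequalities of Lusternik and Schnirelmann say how few levels one can hope for.

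In this paper, we prove such inequalities for coherent sheaves. Our starting point is Nadler's reading of a decomposition of the diagonal kernel as a categorical Morse complex~\cite{Nadler}. He proposes to deduce facts about a category from one such decomposition. We assume that a short decomposition exists and deduce facts about the variety. This settles, over the complex numbers, a problem of Elagin and Lunts~\cite{EL} on the diagonal dimension.

We begin with the problem, then state our results and describe the work on which they draw.

\subsection{Setup}

All varieties are over $\C$. Let $X$ be a smooth connected projective variety of dimension $n\geq 1$, with canonical bundle $\omega$ and bounded derived category of coherent sheaves $D^b(X)$.

Given an object $P$ of a triangulated category, write $\langle P\rangle_1$ for the summands of finite sums of shifts of $P$. Write $\langle P\rangle_{d+1}$ for the summands of extensions of objects of $\langle P\rangle_1$ by objects of $\langle P\rangle_d$. Following~\cite{BF,EL}, the \emph{diagonal dimension} is
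\[
\Ddim X=\min\{d \mid \cO_\Delta\in\langle F\boxtimes G\rangle_{d+1}\text{ for some }F,G\in D^b(X)\}.
\]
It is an upper bound for the Rouquier dimension of $D^b(X)$, and it satisfies~\cite{BF,Rouquier}
\begin{equation}\label{bounds}
n\leq \Ddim X\leq 2n .
\end{equation}
The value $n$ is attained by projective spaces, del Pezzo surfaces and toric varieties~\cite{BF,HHL1}. Exhibiting a resolution of this length is a standard way to verify Orlov's conjecture~\cite{OrlovDim} that the Rouquier dimension is $n$.

Elagin and Lunts expected that $\Ddim X>\dim X$ for most smooth projective varieties; see~\cite{EL} and the introduction of~\cite{Olander}. They conjectured it for curves of positive genus, and Olander~\cite{Olander} proved this. Later work treats orbifold curves~\cite{BGR} and upper bounds for stacks and singular varieties~\cite{LP}. As far as we know, the strict inequality had not been established for any smooth projective variety of dimension at least two.

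\subsection{Shortest resolutions}

Recall that $X$ is \emph{of Fano type} if there is an effective $\mathbb Q$-divisor $D$ such that $(X,D)$ is klt and $-(K_X+D)$ is ample. Such a variety has big anticanonical class and is rationally connected~\cite{Zhang}.

\begin{Theorem}\label{thm fano}
If $\Ddim X=\dim X$, then $X$ is of Fano type.
\end{Theorem}

The proof passes through an exact criterion. For a reflexive sheaf $\cH$ on $X$, consider the finite-dimensional algebra $\End(\cH)$ and its bimodule $\Hom(\cH,\cH\otimes\omega^{-1})$. A Hochschild $n$-cycle $\sum b\otimes a_1\otimes\dots\otimes a_n$ with these coefficients determines a constant
\[
\sum \tr(b\,da_1\wedge\dots\wedge da_n)\in H^0(X,\Omega^n\otimes\omega^{-1})=\C .
\]
We call the cycle a \emph{volume cycle} if this constant is nonzero (see Section~\ref{sec forms}).

\begin{Theorem}\label{thm criterion}
We have $\Ddim X=\dim X$ if and only if some reflexive sheaf on $X$ carries a volume cycle.
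\end{Theorem}

The criterion only sees $X$ in codimension one, which has the following consequence.

\begin{Corollary}\label{cor birational}
Let $X\dashrightarrow Y$ be a birational map of smooth projective $n$-folds whose inverse contracts no divisor. If $\Ddim X=n$, then $\Ddim Y=n$. In particular, the condition $\Ddim=\dim$ is invariant under flips and flops between smooth projective varieties.
\end{Corollary}

\begin{Example}
Take $X=\PP^1$ with coordinates $x,y$, and $\cH=\cO\oplus\cO(1)$. In the chain $y\otimes x-x\otimes y$, read each second factor as a map $\cO\to\cO(1)$ and each first factor as a map $\cO(1)\to\cO(2)=\omega^{-1}$. This is a cycle because $xy=yx$. Its form is the Euler form $y\,dx-x\,dy$, so it is a volume cycle.
\end{Example}

\begin{Example}
The blowup of $\PP^2$ at nine general points has a full exceptional collection, and its Rouquier dimension is two~\cite{Pirozhkov}. Its anticanonical class is not big, so its diagonal dimension is at least three.
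\end{Example}

\subsection{Longest resolutions}

Our second inequality is a cup-length estimate. A derivation $\partial$ of the abstract field $\C$ moves the coefficients of the equations of $X$. It thus defines a Kodaira--Spencer class $\kappa(\partial)\in H^1(X,T_X)$.

\begin{Theorem}\label{thm cup}
Let $\partial_1,\dots,\partial_r$ be derivations of $\C$. If
\[
\kappa(\partial_1)\wedge\dots\wedge\kappa(\partial_r)\neq 0\quad\text{in } H^r(X,\Lambda^rT_X),
\]
then $\Ddim X\geq 2r$.
\end{Theorem}

It follows that the upper bound in~\eqref{bounds} is the typical value.

\begin{Theorem}\label{thm general}
We have $\Ddim X=2\dim X$ in each of the following cases:
\begin{enumerate}\itemsep=0pt
\item[$(1)$] $X$ is a very general member of $|L^{\otimes d}|$, where $L$ is an ample globally generated line bundle on a smooth projective variety of dimension $n+1$, and $d\geq n+2$;
\item[$(2)$] $X$ is a very general polarized abelian variety or K3 surface;
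\item[$(3)$] $X$ is a very general product of curves of positive genus, or a power of an elliptic curve with transcendental $j$-invariant.
\end{enumerate}
Moreover, a very general hypersurface of degree $d\geq 3$ in $\PP^{n+1}$ has $\Ddim X\geq 2n-4\lfloor (n+1)/d\rfloor$.
\end{Theorem}

The last bound shows that the converse of Theorem~\ref{thm fano} fails. For $n\geq5$, a very general hypersurface of degree $n+1$ is Fano and has $\Ddim X\geq 2n-4>n$.

The words ``very general'' cannot be removed.

\begin{Theorem}\label{thm fermat}
A Fermat hypersurface $X\subset\PP^{n+1}$ of degree $d\geq n+2$ satisfies $n+1\leq \Ddim X\leq n+2$. The Fermat cubic curve $E_0$ satisfies $n+1\leq\Ddim E_0^n\leq\lceil 3n/2\rceil$.
\end{Theorem}

\begin{Example}
Every elliptic curve $E$ has $\Ddim E=2$. The surface $E\times E$ has diagonal dimension $4$ if $j(E)$ is transcendental, and $3$ if $j(E)=0$. Thus diagonal dimension is neither additive nor determined by Hodge numbers. In the family of smooth hypersurfaces of degree $n+2$ in $\PP^{n+1}$, it drops from $2n$ to at most $n+2$.
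\end{Example}

\begin{Remark}
We do not decide between $n+1$ and $n+2$ for Fermat hypersurfaces of dimension at least two. Nor do we know whether every surface of Fano type has diagonal dimension two.
\end{Remark}

\subsection{Influences}

\subsubsection{Morse theory of the diagonal}

In~\cite[Section~1.4.3]{Nadler}, Nadler recasts Morse theory as the identity $\Delta=\sum_p U_p\times S_p$ between the diagonal and the products of unstable and stable cells. His guiding principle is to prove statements about all objects at once by working with this single kernel. In the categorical version the sum becomes an iterated cone, glued by a monad. We take this principle from his paper; none of its symplectic assertions is used.

Here the bar resolution plays the role of the Morse complex, and $\Ddim X+1$ is the least possible number of levels. Morphisms of kernels that vanish on a given external product play the role of cohomology classes that vanish on cells. Upper bounds of Morse-theoretic origin were obtained by Bai--C\^ot\'e~\cite{BC} and Hanlon--Hicks--Lazarev~\cite{HHL1,HHL2}, and the latter authors develop the analogy with Lusternik--Schnirelmann category.

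\subsubsection{Tilting objects and orders}

The closest precursors of Theorem~\ref{thm fano} are Olander's theorem and its orbifold extension~\cite{Olander,BGR}. For tilting bundles, the link between small global dimension and positivity of $-K_X$ appears in work of Ballard--Favero~\cite{BF}, Chan~\cite{Chan} and Tomonaga~\cite{Tomonaga}. A local relative is the theorem that centers of homologically homogeneous orders have rational, and in a logarithmic sense klt, singularities~\cite{SVdB,IY}. Our generators are arbitrary complexes, with no vanishing assumed of their extension groups. Lemma~\ref{lem retract} below, together with Theorem~\ref{thm fano}, shows that $X$ is of Fano type whenever it is derived equivalent to a finite-dimensional algebra of global dimension $n$.

\subsubsection{Deformations and factorizations}

The kernel behind Theorem~\ref{thm cup} is the universal obstruction class of Huybrechts--Thomas~\cite{HT}. What we add is that a deformation coming from a derivation of the ground field counts twice toward the number of levels. The upper bounds of Theorem~\ref{thm fermat} adapt the method that Ballard--Favero--Katzarkov~\cite{BFK} used for the Rouquier dimension of Fermat varieties.

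\section{Integral kernels}

This section collects the formal tools. We work in the derived category $D_{qc}(X\times X)$ of quasi-coherent sheaves, and write $\Phi_\cK$ for the integral transform with kernel $\cK$.

\subsection{Basic notions}

Fix a bounded complex of vector bundles $G$ that generates $D^b(X)$, and put $P=G^\vee\boxtimes G$. Every external product is a summand of such a $P$. Hence $\Ddim X$ is the least $d$ such that $\cO_\Delta\in\langle P\rangle_{d+1}$ for some choice of $G$.

Put $A=\Ext^*(G,G)$. To a kernel $\cK$ we attach the graded $A$-bimodule
\[
h(\cK)=\Hom^*(P,\cK)\simeq\Ext^*(G,\Phi_\cK G).
\]

\begin{Definition}
A morphism of kernels is a \emph{ghost} if $h$ sends it to zero.
\end{Definition}

The following is the ghost lemma; see for example~\cite{Rouquier}.

\begin{Lemma}\label{lem ghost}
If $\cK\in\langle P\rangle_d$, then every composite of $d$ ghosts starting at $\cK$ vanishes.
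\end{Lemma}

We will also need to recognize a composite of two ghosts.

\begin{Lemma}\label{lem two}
Let $\cK'\xrightarrow{\alpha}\cQ\xrightarrow{\beta}\cK\xrightarrow{\theta}\cK'[1]$ be an exact triangle. If $h(\beta)$ has a section $s$ as a map of graded $A$-bimodules, then $\theta$ is a composite of two ghosts.
\end{Lemma}

\begin{proof}
Choose a map $\pi:P_0\to\cK$ from a sum of shifts of $P$ such that $h(\pi)$ is surjective. Complete it to a triangle $\cK_1\xrightarrow{\iota}P_0\to\cK\xrightarrow{g}\cK_1[1]$. Then $g$ is a ghost.

Maps out of $P_0$ are the same as bimodule maps out of $h(P_0)$. So there is $\tilde\pi:P_0\to\cQ$ with $h(\tilde\pi)=s\circ h(\pi)$, and it satisfies $\beta\tilde\pi=\pi$. Completing to a map of triangles gives $\gamma:\cK_1\to\cK'$ with $\alpha\gamma=\tilde\pi\iota$ and $\theta=\gamma[1]\circ g$. Now $h(\alpha)h(\gamma)=s\circ h(\pi\iota)=0$. Since $h(\beta)$ is surjective, $h(\alpha)$ is injective. Hence $\gamma$ is a ghost.
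\end{proof}

\subsection{Bar filtration}

Fix a finite ordered affine cover of $X$. Let $B$ be the \v Cech dg algebra of $\mathcal End(G)$, so that $H^*B=A$. For a quasi-coherent sheaf $L$, let $N(L)$ be the \v Cech complex of $\mathcal End(G)\otimes L$, regarded as a $B$-bimodule. We abbreviate $N=N(\omega^{-1})$ and $M=H^*N$.

The object $P$ is a compact generator, so $R\Hom(P,-)$ identifies $D_{qc}(X\times X)$ with the derived category of $B$-bimodules~\cite{BVdB,Keller}. It takes $P$ to the free bimodule $B^e=B\otimes B^{\rm op}$, and $\Delta_*L$ to $N(L)$. If it takes $\cK$ to $\mathbf K$, then
\begin{equation}\label{pairing}
N(L)\otimes^{L}_{B^e}\mathbf K\simeq R\Gamma(X\times X,\Delta_*L\otimes^L\cK),
\end{equation}
naturally in $L$ and $\cK$. Indeed, both sides preserve colimits in $\cK$, and both send $P$ to the bimodule $N(L)$.

Let $\Br_{\leq d}\to B$ be the part of the bar resolution with terms $B\otimes B^{\otimes i}\otimes B[i]$ for $i\leq d$. Then
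\[
C_{\leq d}(B,N)=N\otimes_{B^e}\Br_{\leq d}
\]
consists of the Hochschild chains of length at most $d$. We use unnormalized chains throughout.

\begin{Proposition}\label{prop bar}
The space $\HH_n(B,N)$ is one-dimensional. We have $\cO_\Delta\in\langle P\rangle_{d+1}$ if and only if its generator is represented by a cycle of length at most $d$.
\end{Proposition}

\begin{proof}
The derived dual of $\cO_\Delta$ is $\Delta_*\omega^{-1}[-n]$. So~\eqref{pairing} gives
\[
H^{-n}(N\otimes^L_{B^e}\mathbf K)\simeq\Hom(\cO_\Delta,\cK).
\]
In particular, $\HH_n(B,N)\simeq\Hom(\cO_\Delta,\cO_\Delta)=\C$. Its generator comes from $C_{\leq d}(B,N)$ exactly when $\Br_{\leq d}\to B$ has a section in the derived category.

Since $A$ is finite-dimensional, each term of the bar resolution is quasi-isomorphic to a finite sum of shifts of $B^e$. So a section gives $\cO_\Delta\in\langle P\rangle_{d+1}$.

Conversely, let $Q_i$ be the cone of $\Br_{\leq i}\to B$, and let $Q_{-1}=B$. The usual contraction of the bar resolution, which inserts a unit, is a $\C$-linear null-homotopy of the inclusion $Q_{i-1}\to Q_i$. These inclusions are therefore ghosts. If $\cO_\Delta\in\langle P\rangle_{d+1}$, then $B\to Q_d$ vanishes by Lemma~\ref{lem ghost}, and we obtain a section.
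\end{proof}

\subsection{Generic point}

Let $\eta$ be the generic point of $X$ and $K$ its function field. Put
\[
B_\eta=\End_K(G_\eta),\qquad N_\eta=B_\eta\otimes_K\omega_\eta^{-1},\qquad V=H^*(G_\eta).
\]
The cohomologies of $B_\eta$ and $N_\eta$ are $A_\eta=\End_K(V)$ and $M_\eta=A_\eta\otimes_K\omega_\eta^{-1}$. Restricting \v Cech cochains to the first open set of the cover, and then to $\eta$, gives a dg map $(B,N)\to(B_\eta,N_\eta)$. All Hochschild homology is taken over $\C$.

Let $z\in C_{\leq n}(B,N)$ be a cycle of homological degree $n$. Its component of length $n$ is closed for the internal differential, and so defines an element $\bar z\in M\otimes A^{\otimes n}$. The component of length $n-1$ shows that $\bar z$ is a Hochschild cycle for the graded pair $(A,M)$. We call $\bar z$ the \emph{leading term} of $z$.

\begin{Proposition}\label{prop generic}
The class of $z$ in $\HH_n(B,N)$ is nonzero if and only if the image of $\bar z$ in $\HH_n(A_\eta,M_\eta)$ is nonzero.
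\end{Proposition}

\begin{proof}
The lowest cohomology sheaf of $L\Delta^*\cO_\Delta$ is $\Omega^n$, in degree $-n$. Hence~\eqref{pairing} gives $\HH_n(B,N(L))\simeq H^0(X,\Omega^n\otimes L)$, naturally in $L$. Applying this to $\omega^{-1}\to\omega_\eta^{-1}$ shows that $\HH_n(B,N)\to\HH_n(B,N_\eta)$ is injective. Restriction to $\eta$ is a localization, so $B_\eta\otimes^L_BB_\eta\simeq B_\eta$. Consequently $\HH_*(B,N_\eta)\simeq\HH_*(B_\eta,N_\eta)$.

It remains to detect the image of $z$ in $\HH_n(B_\eta,N_\eta)$. Filter the Hochschild complex by length. The filtration is exhaustive and bounded below, so its spectral sequence converges. The graded algebra $A_\eta$ is Morita equivalent to $K$. By the Hochschild--Kostant--Rosenberg theorem, the second page is
\[
\HH_p(A_\eta,M_\eta)\simeq\Omega^p_{K/\C}\otimes_K\omega_\eta^{-1},
\]
and it is concentrated in internal degree zero. Thus the spectral sequence has a single row, and a cycle of degree $n$ and length at most $n$ is detected by its leading term.
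\end{proof}

\section{Volume cycles}

We now prove Theorem~\ref{thm criterion} and use it to produce anticanonical divisors.

\subsection{Trace forms}\label{sec forms}

Let $\cH$ be a reflexive sheaf on $X$. Let $z=\sum b\otimes a_1\otimes\dots\otimes a_n$ be a Hochschild cycle of $\End(\cH)$ with coefficients in $\Hom(\cH,\cH\otimes\omega^{-1})$. A basis of $\cH_\eta$ turns each $a_i$ into a matrix over $K$, and each $b$ into a matrix over $\omega_\eta^{-1}$. Set
\[
\Theta(z)=\sum\tr(b\,da_1\wedge\dots\wedge da_n)\in\Omega^n_{K/\C}\otimes_K\omega_\eta^{-1}=K .
\]

\begin{Lemma}\label{lem form}
The element $\Theta(z)$ is a constant. It is independent of the basis, even if the basis is chosen over an algebraic extension of $K$. It is nonzero if and only if the image of $z$ in the Hochschild homology of $\End_K(\cH_\eta)$, with the corresponding coefficients, is nonzero.
\end{Lemma}

\begin{proof}
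Up to a nonzero scalar, $\Theta$ is the trace isomorphism from the Hochschild homology of a matrix algebra to that of its ground field, followed by the Hochschild--Kostant--Rosenberg isomorphism. Inner automorphisms act trivially on Hochschild homology. See~\cite[Sections~1.2 and~3.2]{Loday} for these facts, which give the last two assertions.

Computing in local frames now shows that $\Theta(z)$ is regular wherever $\cH$ is locally free. The complement of this locus has codimension at least two, so $\Theta(z)$ is constant.
\end{proof}

\begin{Definition}
The cycle $z$ is a \emph{volume cycle} if $\Theta(z)\neq0$.
\end{Definition}

\subsection{The criterion}

\begin{proof}[Proof of Theorem~\ref{thm criterion}]
Suppose $\Ddim X=n$. By Propositions~\ref{prop bar} and~\ref{prop generic}, for a suitable $G$ there is a Hochschild $n$-cycle $\bar z$ of $(A,M)$ with nonzero image in $\HH_n(A_\eta,M_\eta)$.

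Let $\cH^i$ be the double dual of the $i$-th cohomology sheaf of $G$, and put $\cH=\bigoplus_i\cH^i$. Elements of $A$ and $M$ act on cohomology sheaves. So the map to $(A_\eta,M_\eta)$ factors through the pair
\[
\big(\End(\cH),\ \Hom(\cH,\cH\otimes\omega^{-1})\big),
\]
graded so that maps from $\cH^i$ to $\cH^j$ have degree $j-i$. Shifting each $\cH^i$ back to degree zero is a graded Morita equivalence between this pair and the same pair placed in degree zero. It is compatible with passage to $\eta$. We obtain an ordinary Hochschild $n$-cycle with nonzero image at $\eta$, and this is a volume cycle by Lemma~\ref{lem form}.

Conversely, suppose $\cH$ carries a volume cycle $z_0$. Choose $G$ quasi-isomorphic to the direct sum of $\cH$ and a vector bundle that generates $D^b(X)$. Then $B$ and $N$ have no cohomology in negative degrees. Extension by zero makes $z_0$ a cycle of $(H^0B,H^0N)$, with the same form. Consider the maps
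\[
(H^0B,H^0N)\longleftarrow(\tau_{\leq0}B,\tau_{\leq0}N)\longrightarrow(B,N).
\]
The left one induces a surjective quasi-isomorphism on $C_{\leq n}$. Hence $z_0$ is the leading term of a cycle $z\in C_{\leq n}(B,N)$. The class of $z$ is nonzero by Proposition~\ref{prop generic} and Lemma~\ref{lem form}. Proposition~\ref{prop bar} gives $\Ddim X\leq n$, and~\eqref{bounds} gives equality.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor birational}]
There is an open set $U\subset Y$, with complement of codimension at least two, that is identified with an open set of $X$. Restrict a reflexive sheaf carrying a volume cycle from $X$ to $U$, and extend it reflexively to $Y$. All of the maps in the cycle extend, and its form is unchanged.
\end{proof}

\subsection{Traces of words}

For the rest of this section, fix a volume cycle $z$ on $\cH$, scaled so that $\Theta(z)=1$. Call the finitely many maps that occur in $z$ \emph{letters}. Give weight zero to each $a_i$ and weight one to each $b$.

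A word $w$ of weight $m$ defines a map $\cH\to\cH\otimes\omega^{-m}$. Its trace is regular in codimension one, so
\[
\tr(w)\in H^0(X,\omega^{-m}).
\]
Let $R$ be the graded subalgebra of the anticanonical ring generated by these traces. Traces of words in finitely many matrices generate a finitely generated algebra~\cite{Procesi}. Since $R_0=\C$, we can therefore choose nonzero generators $s_1,\dots,s_l$ of $R$, of positive weights $m_1,\dots,m_l$. For the moment we allow $l=0$.

Let $\overline K$ be an algebraic closure of $K$, and let $\Omega\in\Omega^n_{\overline K/\C}$ be nonzero. Pairing with $\Omega$ turns each $b$ into an endomorphism $b_\Omega$ of $\cH_\eta\otimes\overline K$. It likewise turns each $s\in R_m$ into an element $s_\Omega=\langle s,\Omega^{\otimes m}\rangle$ of $\overline K$. The equation $\Theta(z)=1$ becomes
\[
\Omega=\sum\tr(b_\Omega\,da_1\wedge\dots\wedge da_n).
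\]

Choose a composition series of $\cH_\eta\otimes\overline K$ for the action of the letters, with simple quotients $V_1,\dots,V_t$. This choice does not involve $\Omega$, since changing $\Omega$ only rescales letters. In an adapted basis, the letters and their differentials are block triangular. Hence
\begin{equation}\label{blocks}
\Omega=\sum_{j=1}^t\sum\tr\big(b_\Omega|_{V_j}\;d(a_1|_{V_j})\wedge\dots\wedge d(a_n|_{V_j})\big)
\end{equation}
for \emph{any} choice of bases of the $V_j$.

\begin{Lemma}\label{lem lattice}
Let $K'\subset\overline K$ be an extension of $K$ over which $\Omega$ and the composition series are defined, and regard each $V_j$ as a $K'$-vector space. Let $O\subset K'$ be a $\C$-subalgebra that is integrally closed in $K'$ and contains $s_\Omega$ for every homogeneous $s\in R$. Then the $O$-span $\Lambda_j\subset\End_{K'}(V_j)$ of all words spans $\End_{K'}(V_j)$ over $K'$. It is contained in a free $O$-module of rank $(\dim V_j)^2$.
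\end{Lemma}

\begin{proof}
The first assertion is Burnside's theorem, as $V_j$ is absolutely simple. The traces of all powers of a word $w$ lie in $O$. By Newton's identities, the eigenvalues of $w$ are integral over $O$. Therefore $\tr(w|_{V_j})\in O$.

Choose words that form a basis of $\End_{K'}(V_j)$. Every element of $\Lambda_j$ pairs with them into $O$ under the trace form. So $\Lambda_j$ lies in the $O$-span of the dual basis.
\end{proof}

\subsection{Bigness}

\begin{Proposition}\label{prop big}
We have $l\geq1$, and $-K_X$ is big.
\end{Proposition}

\begin{proof}
Let $K_0\subset K$ be the field generated by ratios of elements of $R$ of equal weight. It suffices to show that $K_0$ has transcendence degree $n$. Suppose it has smaller transcendence degree, and let $O$ be its algebraic closure in $\overline K$.

If $l=0$, choose any $\Omega$. Otherwise choose $\Omega$ with $(s_1)_\Omega=1$. For $s\in R_m$ we then have $(s_\Omega)^{m_1}=s^{m_1}/s_1^m\in K_0$. In either case, Lemma~\ref{lem lattice} applies with $K'=\overline K$.

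By counting dimensions, $\Lambda_j\otimes_O\overline K\simeq\End(V_j)$. As $O$ is algebraically closed, $\Lambda_j$ is a matrix algebra over $O$. So $V_j$ has a basis in which every letter has entries in $O$. By~\eqref{blocks}, the form $\Omega$ lies in the image of $\Omega^n_{O/\C}=0$. This is a contradiction.
\end{proof}

\subsection{Discrepancies}

For a prime divisor $E$ on a smooth birational model $Y\to X$, write $A_X(E)=1+\ord_E(K_{Y/X})$ for its log discrepancy.

\begin{Proposition}\label{prop klt}
For every such $E$, there is an index $i$ with $\ord_E(s_i)<m_iA_X(E)$.
\end{Proposition}

\begin{proof}
Suppose $\ord_E(s_i)\geq m_iA_X(E)$ for all $i$. Choose local coordinates $y_1,\dots,y_n$ at a general point of $E$, with $E=\{y_1=0\}$, and take
\[
\Omega=\frac{dy_1}{y_1}\wedge dy_2\wedge\dots\wedge dy_n .
\]
The ratio of $\Omega$ to a local generator of $\omega$ has order $-A_X(E)$ along $E$. Hence
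\[
\ord_E\big((s_i)_\Omega\big)=\ord_E(s_i)-m_iA_X(E)\geq0 .
\]

Let $K'$ be a finite extension of $K$ over which the composition series is defined. Let $E'$ be a prime divisor over $E$ on the normalization of $Y$ in $K'$, and let $O$ be its local ring. Lemma~\ref{lem lattice} shows that $\Lambda_j$ is a finite algebra over the discrete valuation ring $O$. It therefore preserves a lattice in $V_j$. In a basis of this lattice, every letter has entries in $O$. By~\eqref{blocks}, the form $\Omega$ is regular along $E'$.

On the other hand, $y_1$ is a unit times a positive power of a uniformizer of $O$, and $y_2,\dots,y_n$ give a transcendence basis of the residue field. In characteristic zero, it follows that $\Omega$ has a simple pole along $E'$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm fano}]
By Theorem~\ref{thm criterion} there is a volume cycle, so the preceding results apply. Let $m\geq2$ be a common multiple of the $m_i$. Let $D$ be a general member of the linear subsystem of $|-mK_X|$ spanned by the sections $s_i^{m/m_i}$.

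By Proposition~\ref{prop klt}, the base ideal of this system has order less than $mA_X(E)$ along every $E$. Bertini's theorem on a log resolution of the ideal then shows that $(X,\frac1mD)$ is klt.

By Proposition~\ref{prop big}, we can write $-K_X\sim_{\mathbb Q}H+D'$ with $H$ ample and $D'$ effective. For small rational $\epsilon>0$, put $D_\epsilon=\frac{1-\epsilon}{m}D+\epsilon D'$. The pair $(X,D_\epsilon)$ is klt, and $-(K_X+D_\epsilon)\sim_{\mathbb Q}\epsilon H$ is ample.
\end{proof}

\section{Kodaira--Spencer classes}

We return to an arbitrary generator $G$, and construct ghosts from derivations of the ground field.

\subsection{Kernels from derivations}

Let $\partial$ be a derivation of $\C$; no continuity is assumed. Let $X'$ be the base change of $X$ along the ring homomorphism
\[
\C\longrightarrow\C[\varepsilon]/(\varepsilon^2),\qquad c\longmapsto c+\varepsilon\,\partial c .
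\]
We regard $X'$ as a $\C$-scheme through the constants of $\C[\varepsilon]$. It is a first-order deformation of $X$, with closed embedding $i:X\to X'$. The projection $\rho:X'\to X$ is flat and satisfies $\rho i=\mathrm{id}$, but it need not be $\C$-linear. By definition, $\kappa(\partial)$ is the class of the extension
\begin{equation}\label{ks}
0\longrightarrow\cO_X\xrightarrow{\ d\varepsilon\ }\Omega_{X'/\C}|_X\longrightarrow\Omega_X\longrightarrow0 .
\end{equation}

Let $\Gamma\subset X\times X'$ be the graph of $i$, and let $\cJ$ be its ideal. The kernel $\cQ_\infty=L(1\times i)^*\cO_\Gamma$ represents the functor $Li^*i_*$. Its cohomology sheaf in each degree $\leq0$ is $\cO_\Delta$. The truncation $\cQ=\tau_{\geq-1}\cQ_\infty$ thus fits into a triangle
\begin{equation}\label{triangle}
\cO_\Delta[1]\longrightarrow\cQ\longrightarrow\cO_\Delta\xrightarrow{\ \theta(\partial)\ }\cO_\Delta[2].
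\end{equation}

\begin{Lemma}\label{lem symbol}
Up to sign, $\theta(\partial)$ is the composite of the universal Atiyah class $\cO_\Delta\to\Delta_*\Omega_X[1]$ with $\Delta_*\kappa(\partial)[1]$.
\end{Lemma}

\begin{proof}
We recall the argument of~\cite{HT}. The kernel $\cQ$ is the two-term complex $\cJ/\varepsilon\cJ\to\cO_{X\times X}$. If $\mathcal I$ is the ideal of the diagonal, we have an exact sequence
\[
0\longrightarrow\cO_\Delta\xrightarrow{\ \varepsilon\ }\cJ/\varepsilon\cJ\longrightarrow\mathcal I\longrightarrow0 .
\]
The map $\cJ/\varepsilon\cJ\to\cJ/\cJ^2\simeq\Omega_{X'/\C}|_X$ exhibits it as the pullback of~\eqref{ks} along $\mathcal I\to\mathcal I/\mathcal I^2$. The universal Atiyah class is the composite $\cO_\Delta\to\mathcal I[1]\to(\mathcal I/\mathcal I^2)[1]$, and the assertion follows.
\end{proof}

\begin{Proposition}\label{prop double}
For every generator $G$, the morphism $\theta(\partial)$ is a composite of two ghosts.
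\end{Proposition}

\begin{proof}
For $F\in D^b(X)$, the unit of adjunction gives a map $\rho^*F\to i_*Li^*\rho^*F=i_*F$. Apply $Li^*$ and compose with the truncation to obtain
\[
\sigma_F:F=Li^*\rho^*F\longrightarrow Li^*i_*F\longrightarrow\Phi_\cQ F .
\]
By the triangle identity, $\sigma_F$ is a section of $\Phi_\cQ F\to F$. It commutes with shifts and is natural for all morphisms in $D^b(X)$.

Now consider the map
\[
A=h(\cO_\Delta)\longrightarrow h(\cQ)=\Ext^*(G,\Phi_\cQ G),\qquad a\longmapsto\sigma_G\circ a .
\]
It is visibly right $A$-linear, and it is left $A$-linear by naturality. So it is a bimodule section of $h(\cQ)\to h(\cO_\Delta)$. Lemma~\ref{lem two}, applied to~\eqref{triangle}, completes the proof.
\end{proof}

\begin{Remark}
The splitting $\sigma$ exists on the triangulated category, but it need not come from a morphism of kernels over $\C$. The class $\theta(\partial)$ is the obstruction to splitting the kernel itself.
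\end{Remark}

\subsection{Cup-length}

\begin{proof}[Proof of Theorem~\ref{thm cup}]
The local-to-global spectral sequence
\[
H^q(X,\Lambda^pT_X)\Longrightarrow\Ext^{p+q}(\cO_\Delta,\cO_\Delta)
\]
is multiplicative, and it degenerates in characteristic zero~\cite{Swan}. By Lemma~\ref{lem symbol}, the class $\theta(\partial_i)$ is detected by $\pm\kappa(\partial_i)\in H^1(X,T_X)$. So the product $\theta(\partial_1)\cdots\theta(\partial_r)$ is detected by the wedge product of the $\kappa(\partial_i)$, and is nonzero.

By Proposition~\ref{prop double}, this product is a composite of $2r$ ghosts, whichever $G$ is chosen. Lemma~\ref{lem ghost} gives $\cO_\Delta\notin\langle P\rangle_{2r}$ for every $G$. Therefore $\Ddim X\geq2r$.
\end{proof}

\subsection{Very general fibers}

\begin{Lemma}\label{lem family}
Let $X$ be a very general fiber of a smooth projective family over a smooth connected variety $S$, lying over $s\in S$. Then every class in the image of the Kodaira--Spencer map $T_sS\to H^1(X,T_X)$ is of the form $\kappa(\partial)$.
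\end{Lemma}

\begin{proof}
The family is defined over a countable algebraically closed field $k_0\subset\C$. A very general point $s$ lies over the generic point of the model of $S$, and so gives an embedding $k_0(S)\subset\C$. A tangent vector at $s$ is then a $k_0$-derivation $k_0(S)\to\C$. It extends to a derivation $\partial$ of $\C$. The deformation $X'$ defined by $\partial$ is the pullback of the family along the tangent vector.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm general}]
By~\eqref{bounds}, Theorem~\ref{thm cup} and Lemma~\ref{lem family}, it suffices to find nonzero products of Kodaira--Spencer classes. An $r$-fold product is certainly nonzero if contraction with it gives a nonzero map $H^{p,q}\to H^{p-r,q+r}$.

First let $X\subset\PP^{n+1}$ be a smooth hypersurface of degree $d\geq3$. Its Jacobian ring $J$ is generated in degree one, and is nonzero exactly in degrees $0,\dots,(n+2)(d-2)$. By Griffiths' description~\cite[Chapter~6]{Voisin}, the primitive part of $H^{n-q,q}$ is $J_{(q+1)d-n-2}$. Up to nonzero scalars, the Kodaira--Spencer classes act by multiplication by $J_d$.

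Put $c=\lfloor(n+1)/d\rfloor$, so that $(c+1)d\geq n+2$. We may assume $n\geq 2c$, since otherwise the asserted bound is empty. Then
\[
(J_d)^{n-2c}\cdot J_{(c+1)d-n-2}=J_{(n-c+1)d-n-2}\neq0 .
\]
So there is a nonzero product of length $n-2c$, which proves the last assertion of the theorem. If $d\geq n+2$, then $c=0$, and some iterated map $H^{n,0}\to H^{0,n}$ is nonzero.

For (1), choose sections of $L$ defining a finite map from the ambient variety to $\PP^{n+1}$. The preimage of a general hypersurface of degree $d$ is a smooth member of $|L^{\otimes d}|$. Pullback of cohomology is an injective map of variations of Hodge structure over an open set of such hypersurfaces. Hence the iterated Kodaira--Spencer map
\[
\operatorname{Sym}^nT_sS\otimes H^{n,0}\longrightarrow H^{0,n}
\]
is nonzero at some point of the space $S$ of smooth members. Being a map of vector bundles, it is nonzero on a dense open set.

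For (2), the deformations of a polarized abelian variety are the symmetric maps $H^0(\Omega^1)\to H^1(\cO)$. If $\kappa$ is an invertible one, then $\kappa^n$ is a nonzero multiple of its determinant. For a K3 surface, the product on the $20$-dimensional space $H^1(T_X)$ is nondegenerate. So it does not vanish on the $19$-dimensional space of polarized deformations.

For (3), let $\kappa_i$ be a nonzero Kodaira--Spencer class of the $i$-th curve. The K\"unneth formula gives $(\sum\kappa_i)^n=n!\,\kappa_1\cdots\kappa_n\neq0$, which handles very general products. If $j(E)$ is transcendental, choose $\partial$ with $\partial j(E)\neq0$. The resulting deformation of $E$ is nontrivial, and the same formula applies to the class $\kappa(\partial)$ of $E^n$.
\end{proof}

\section{Fermat varieties}

In this last section, we build short resolutions out of the vertices and arrows of quivers.

\subsection{Retracts}

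\begin{Definition}
Let $\Lambda$ be a finite-dimensional algebra. We say that $X$ is a \emph{retract} of $\Lambda$ if the diagonal bimodule $B$ is a summand of $\mathcal V\otimes^L_\Lambda\mathcal U$, for a $(B,\Lambda)$-bimodule $\mathcal V$ and a $(\Lambda,B)$-bimodule $\mathcal U$ that both have finite-dimensional cohomology.
\end{Definition}

By derived Morita theory~\cite{Toen}, this holds whenever there are dg functors from $D^b(X)$ to $\operatorname{Perf}\Lambda$ and back whose composite contains the identity as a summand. The notion depends only on the derived equivalence class of $\Lambda$. If $X_1$ and $X_2$ are retracts of $\Lambda_1$ and $\Lambda_2$, then $X_1\times X_2$ is a retract of $\Lambda_1\otimes\Lambda_2$.

\begin{Lemma}\label{lem retract}
If $X$ is a retract of an algebra $\Lambda$ of global dimension at most $d$, then $\Ddim X\leq d$.
\end{Lemma}

\begin{proof}
Over $\C$, the global dimension of $\Lambda$ equals its projective dimension as a bimodule. So $\Lambda\in\langle\Lambda\otimes_\C\Lambda\rangle_{d+1}$, and hence $B\in\langle\mathcal V\otimes_\C\mathcal U\rangle_{d+1}$. Since $B$ is smooth, one-sided modules with finite-dimensional cohomology are perfect. Thus $\mathcal V\otimes_\C\mathcal U$ corresponds to an external product of objects of $D^b(X)$.
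\end{proof}

\subsection{Matrix factorizations}

Let $W=x_0^d+\dots+x_{n+1}^d$ with $d\geq n+2$, and let $X=\{W=0\}$. Let $\mathbb L$ be the abelian group generated by $\vec x_0,\dots,\vec x_{n+1}$, subject to $d\vec x_0=\dots=d\vec x_{n+1}$. Write $\MF^{\mathbb Z}(W)$ and $\MF^{\mathbb L}(W)$ for the dg categories of graded matrix factorizations. We use two known results.
\begin{enumerate}\itemsep=0pt
\item[(a)] The category $D^b(X)$ is equivalent to an admissible subcategory of the homotopy category of $\MF^{\mathbb Z}(W)$~\cite{OrlovSing}. By uniqueness of enhancements~\cite{LO}, we may take the embedding to be a dg functor.
\item[(b)] The category $\MF^{\mathbb L}(W)$ is Morita equivalent to $(\C A_{d-1})^{\otimes(n+2)}$, where $\C A_{d-1}$ is the path algebra of the linear quiver with $d-1$ vertices~\cite{FU}.
\end{enumerate}

\begin{Proposition}\label{prop fermat}
The Fermat hypersurface $X$ is a retract of $(\C A_{d-1})^{\otimes(n+2)}$.
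\end{Proposition}

\begin{proof}
The degree map $\mathbb L\to\mathbb Z$ is surjective with finite kernel. Dually, $\mathbb G_m$ has finite index in the group $\Hom(\mathbb L,\mathbb G_m)$. We therefore have dg functors of induction and restriction
\[
\MF^{\mathbb Z}(W)\longrightarrow\MF^{\mathbb L}(W)\longrightarrow\MF^{\mathbb Z}(W).
\]
Their composite is the direct sum of the pullbacks by a set of coset representatives, so it contains the identity as a summand. Precede it by the embedding in (a), and follow it by an adjoint of that embedding. The result still contains the identity as a summand, and it factors through the category in (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm fermat}]
None of the varieties in question has big anticanonical class. So the lower bounds follow from Theorem~\ref{thm fano} and~\eqref{bounds}.

A tensor product of $r$ path algebras of acyclic quivers has global dimension at most $r$. Proposition~\ref{prop fermat} and Lemma~\ref{lem retract} thus give $\Ddim X\leq n+2$ for the Fermat hypersurface.

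The curve $E_0$ is a retract of $(\C A_2)^{\otimes3}$, so $E_0^n$ is a retract of $(\C A_2)^{\otimes3n}$. The algebra $\C A_2\otimes\C A_2$ of the commutative square is derived equivalent to the path algebra $\C D_4$. Grouping the factors in pairs exhibits $E_0^n$ as a retract of a tensor product of $\lceil3n/2\rceil$ path algebras. Lemma~\ref{lem retract} gives the remaining bound.
\end{proof}

\begin{Example}
Let us return to the squares of elliptic curves, where all three arguments meet. No abelian surface carries a volume cycle, so its diagonal needs at least four levels. When $j(E)=0$, the algebra $(\C D_4)^{\otimes3}$ supplies a presentation of the diagonal of $E\times E$ with exactly four. When $j(E)$ is transcendental, the class $\theta(\partial)^2$ is a nonzero composite of four ghosts, and five levels are required.
\end{Example}

\begin{thebibliography}{99}\itemsep=0pt

\bibitem{BC} S.~Bai, L.~C\^ot\'e, On the Rouquier dimension of wrapped Fukaya categories and a conjecture of Orlov, arXiv:2110.10663.

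\bibitem{BF} M.~Ballard, D.~Favero, Hochschild dimensions of tilting objects, \emph{Int. Math. Res. Not.} (2012), 2607--2645.

\bibitem{BFK} M.~Ballard, D.~Favero, L.~Katzarkov, A category of kernels for equivariant factorizations, II: further implications, \emph{J. Math. Pures Appl.} \textbf{102} (2014), 702--757.

\bibitem{BGR} A.~Bhaduri, I.~Goldberg, A.-A.~Robotis, Dimension theory of noncommutative curves, arXiv:2410.18061.

\bibitem{BVdB} A.~Bondal, M.~Van den Bergh, Generators and representability of functors in commutative and noncommutative geometry, \emph{Mosc. Math. J.} \textbf{3} (2003), 1--36.

\bibitem{Chan} D.~Chan, 2-hereditary algebras and almost Fano weighted surfaces, \emph{J. Algebra} \textbf{478} (2017), 92--132.

\bibitem{EL} A.~Elagin, V.~Lunts, Three notions of dimension for triangulated categories, \emph{J. Algebra} \textbf{569} (2021), 334--376.

\bibitem{FU} M.~Futaki, K.~Ueda, Homological mirror symmetry for Brieskorn--Pham singularities, \emph{Selecta Math.} \textbf{17} (2011), 435--452.

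\bibitem{HHL1} A.~Hanlon, J.~Hicks, O.~Lazarev, Resolutions of toric subvarieties by line bundles and applications, arXiv:2303.03763.

\bibitem{HHL2} A.~Hanlon, J.~Hicks, O.~Lazarev, Relating categorical dimensions in topology and symplectic geometry, preprint, 2023.

\bibitem{HT} D.~Huybrechts, R.~Thomas, Deformation-obstruction theory for complexes via Atiyah and Kodaira--Spencer classes, \emph{Math. Ann.} \textbf{346} (2010), 545--569.

\bibitem{IY} C.~Ingalls, T.~Yasuda, Log centres of noncommutative crepant resolutions are Kawamata log terminal: remarks on a paper of Stafford and Van den Bergh, \emph{Math. Res. Lett.} (2023).

\bibitem{Keller} B.~Keller, Deriving DG categories, \emph{Ann. Sci. \'Ecole Norm. Sup.} \textbf{27} (1994), 63--102.

\bibitem{LP} P.~Lank, F.~Peng, Remarks on diagonal dimension for algebraic stacks, arXiv:2605.13416.

\bibitem{Loday} J.-L.~Loday, \emph{Cyclic homology}, 2nd ed., Springer, 1998.

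\bibitem{LO} V.~Lunts, D.~Orlov, Uniqueness of enhancement for triangulated categories, \emph{J. Amer. Math. Soc.} \textbf{23} (2010), 853--908.

\bibitem{Nadler} D.~Nadler, Fukaya categories as categorical Morse homology, \emph{SIGMA} \textbf{10} (2014), 018.

\bibitem{Olander} N.~Olander, The diagonal dimension of curves, arXiv:2106.15657.

\bibitem{OrlovSing} D.~Orlov, Derived categories of coherent sheaves and triangulated categories of singularities, in \emph{Algebra, arithmetic, and geometry}, Vol.~II, Progr. Math. \textbf{270}, Birkh\"auser, 2009, 503--531.

\bibitem{OrlovDim} D.~Orlov, Remarks on generators and dimensions of triangulated categories, \emph{Mosc. Math. J.} \textbf{9} (2009).

\bibitem{Pirozhkov} D.~Pirozhkov, Rouquier dimension of some blow-ups, arXiv:1908.08283.

\bibitem{Procesi} C.~Procesi, The invariant theory of $n\times n$ matrices, \emph{Adv. Math.} \textbf{19} (1976), 306--381.

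\bibitem{Rouquier} R.~Rouquier, Dimensions of triangulated categories, \emph{J. K-Theory} \textbf{1} (2008), 193--256.

\bibitem{SVdB} J.~T.~Stafford, M.~Van den Bergh, Noncommutative resolutions and rational singularities, \emph{Michigan Math. J.} \textbf{57} (2008), 659--674.

\bibitem{Swan} R.~Swan, Hochschild cohomology of quasiprojective schemes, \emph{J. Pure Appl. Algebra} \textbf{110} (1996), 57--80.

\bibitem{Toen} B.~To\"en, The homotopy theory of dg-categories and derived Morita theory, \emph{Invent. Math.} \textbf{167} (2007), 615--667.

\bibitem{Tomonaga} R.~Tomonaga, Weak del Pezzo surfaces are characterized by the existence of 2-tilting bundles, preprint, 2025.

\bibitem{Voisin} C.~Voisin, \emph{Hodge theory and complex algebraic geometry II}, Cambridge University Press, 2003.

\bibitem{Zhang} Q.~Zhang, Rational connectedness of log $\mathbb Q$-Fano varieties, \emph{J. Reine Angew. Math.} \textbf{590} (2006), 131--142.

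\end{thebibliography}

\end{document}
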